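\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\ab}{ab}
\def\Pr{\mathbf{Pr}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmm}{Theorem}
\newtheorem{corr}[thmm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{nota}{Notation}
\theoremstyle{remark}
\newtheorem{remm}[thmm]{Remark}

\title{The simplicial norm of random groups at all densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The simplicial norm of a $2$-dimensional homology class measures the genus needed to represent its multiples by surfaces. For random groups, Calegari and Walker estimated it on random subspaces of fixed dimension.

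We determine it up to a multiplicative constant on the whole second homology, at every density $d<\frac12$. For every class, it is comparable to a stable commutator length in the free group. For a typical class $\alpha$, it is comparable to the Lorentz norm $\sum_j\alpha_j^*\,\ell/\log(j\ell)$, where $\ell$ is the length of the relators. This formula holds for all classes if and only if the number $N$ of relators satisfies $\log N=O(\ell^{1/3})$. Beyond this threshold we give sharp upper and lower bounds.

This answers, up to constants, the case of the simplicial norm in Gromov's 2003 problem on the asymptotic invariants of random groups.
\end{abstract}

\tableofcontents

\section{Introduction}

The \textit{simplicial norm} $\|\alpha\|$ of a real homology class $\alpha$ was defined by M. Gromov in \cite{Gro82}. It is the infimum of $\sum|c_\sigma|$ over the singular cycles $\sum c_\sigma\sigma$ representing $\alpha$. In general it is only a seminorm. On the second homology of a hyperbolic group it is a norm (see \cite{Min01}), but its values are known in few cases.

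Its relative version is the \textit{stable commutator length}, denoted $\scl$. In a free group, $\scl$ can be computed by linear programming, as shown by D. Calegari in \cite{Cal09b}. We refer to \cite{Cal09a} for both notions.

\subsection*{Random groups and their second homology}

Fix $m\geq2$ and put $q=2m-1$. \textit{Throughout the paper, $\log$ is the logarithm in base $q$.} Let $r_1,\dots,r_N$ be independent uniform cyclically reduced words of length $\ell$ in the free group $F$ on $x_1,\dots,x_m$, and let
\[G=\langle x_1,\dots,x_m\mid r_1,\dots,r_N\rangle .\]
We fix $d<\frac12$ and allow any $N=N(\ell)\leq q^{d\ell}$. The choice $N=\lfloor q^{d\ell}\rfloor$ is the \textit{density model} of \cite{Gro93}. An event holds \textit{asymptotically almost surely} (a.a.s.) if its probability tends to $1$ as $\ell\to\infty$.

A.a.s.\ the group $G$ is hyperbolic and its presentation complex $X$ is aspherical (\cite{Gro93}, \cite{Oll04}, \cite{Oll05}). Writing $\ab:F\to\mathbb Z^m$ for the abelianization, we then have
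\[H_2(G;\R)=\Big\{\alpha\in\R^N:\ \sum_i\alpha_i\ab(r_i)=0\Big\}.\]
We write $\scl(\alpha)$ for the stable commutator length of the chain $\sum\alpha_ir_i$ in $F$.

In \cite{Gro03} Section 1.9, Gromov asked for the evaluation of several asymptotic invariants of random groups, among them the simplicial norm on homology. In 2013, D. Calegari and A. Walker \cite{CW13} proved that a random word of length $\ell$ in $[F,F]$ has $\scl$ asymptotic to $\ell/(6\log\ell)$. They also proved that on the span of a fixed number of such words, $\scl$ is asymptotic to this multiple of the $L^1$ norm. The resulting estimate for the simplicial norm on random subspaces of $H_2$ of fixed dimension is stated in \cite{CW15}. N. Heuer and C. L\"oh \cite{HL22} compared the simplicial norm with $\scl$ for one-relator small cancellation groups, and deduced the asymptotics for random one-relator groups.

At positive density the dimension of $H_2(G;\R)$ is exponential in $\ell$. At high density, moreover, the presentation is far from small cancellation. As we show below, the norm on the whole space is then not comparable to any multiple of the $L^1$ norm.

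\subsection*{Main results}

The letters $c$ and $C$ stand for positive constants that depend only on $m$ and may change from line to line. We put
\[\varepsilon=1-2d,\qquad L=\log(N\ell),\qquad K=\ell/L .\]
Thus $K\geq1$ for large $\ell$, and $K\to1/d$ in the density model. The first result reduces the problem, for all classes at once, to the free group.

\begin{thmm}\label{T1} A.a.s.\ every $\alpha\in H_2(G;\R)$ satisfies
\[\|\alpha\|\ \leq\ 4\scl(\alpha)\ \leq\ \Big(1+\frac{C}{\varepsilon^2K}\Big)\|\alpha\| .\]
\end{thmm}

The factor is bounded at every density $d<\frac12$, and it tends to $1$ when $\log N=o(\ell)$. By \cite{Cal09b}, the norm of every class is therefore given, up to this factor, by an explicit linear program.

For $a\in\R^N$, let $a_1^*\geq\dots\geq a_N^*$ be the numbers $|a_i|$ in decreasing order. A non-increasing positive sequence $u=(u_j)$ defines the \textit{Lorentz norm} $|a|_u=\sum_ju_ja_j^*$. We write $|a|_1$ and $|a|_2$ for the usual $L^1$ and Euclidean norms. Three sequences will occur:
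\[w_j=\frac{\ell}{\log(j\ell)},\qquad w_j^-=\min\{w_j,K^2\},\qquad w_j^+=w_j+\sqrt{\ell\log(qN/j)} .\]

\begin{thmm}\label{T2}\
\begin{enumerate}
\item A.a.s.\ every $\alpha\in H_2(G;\R)$ satisfies
\[c\,\varepsilon^2|\alpha|_{w^-}\leq\|\alpha\|\leq C|\alpha|_{w^+}.\]
\item Let $a=a(\ell)\in\R^N$ be non-random, and let $\alpha$ be its orthogonal projection on $H_2(G;\R)$. Then a.a.s.
\[c\,\varepsilon^2|\alpha|_{w}\leq\|\alpha\|\leq C|\alpha|_{w}.\]
If $\log N\geq\ell^{1/3}$, then also a.a.s.\ $|\alpha-a|_w\leq\ell^{-1/4}|a|_w$.
\end{enumerate}
\end{thmm}

So a typical class spread evenly over $j$ relators has norm of order $\ell/\log(j\ell)$ per relator. The two terms that distinguish $w^\pm$ from $w$ are both attained by exceptional classes.

\begin{thmm}\label{T3} Suppose that $\log N\geq\ell^{1/3}$. A.a.s.\ the following hold.
\begin{enumerate}
\item For every $1\leq j\leq cN$ there is a class $\alpha$ with $2j$ coordinates equal to $\pm1$ and the others zero, such that
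\[\|\alpha\|\geq c\,\varepsilon^2j\sqrt{\ell\log(qN/j)} .\]
\item Every $a\in\R^{\lfloor N/2\rfloor}$ is the list of the first $\lfloor N/2\rfloor$ coordinates of a class $\alpha$ with $\|\alpha\|\leq CK^2|a|_1$.
\end{enumerate}
\end{thmm}

In the density model, the norm per relator thus ranges from order $1$ to order $\ell$.

\begin{corr}\label{C4} Let $0<d<\frac12$ and $N=\lfloor q^{d\ell}\rfloor$. A.a.s.
\[\frac{c\,\varepsilon^2}{d}\leq\min_{\alpha\neq0}\frac{\|\alpha\|}{|\alpha|_1}\leq\frac Cd,
\qquad
c\,\varepsilon^2\sqrt d\,\ell\leq\max_{\alpha\neq0}\frac{\|\alpha\|}{|\alpha|_1}\leq C\sqrt d\,\ell .\]
\end{corr}

We also obtain a phase transition in the number of relators.

\begin{corr}\label{C5} If $\log N\leq A\ell^{1/3}$, then a.a.s.\ $\|\cdot\|$ and $|\cdot|_w$ are equivalent on $H_2(G;\R)$, with constants depending only on $m$ and $A$. If $\ell^{-1/3}\log N\to\infty$, then $\max_{\alpha\ne0}\|\alpha\|/|\alpha|_w\to\infty$ in probability.
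\end{corr}

\begin{remm} In Theorem \ref{T2} we do not determine a leading constant, as \cite{CW13} does in fixed dimension. We also do not claim that the power of $\varepsilon$ is optimal.
\end{remm}

\subsection*{Outline of the paper}

Section 2 collects facts on quasimorphisms, pictures on surfaces and graph separators. Section 3 estimates $\scl$ on combinations of random words, and bounds the repetitions in an arbitrary ordered family of relators (Lemma \ref{copies}). The threshold for a repetition depends on the rank of the word being repeated, and this is what produces Lorentz norms.

In Section 4 we turn that bound into an inequality for pictures on closed surfaces of any genus. Its main consequence is that the genus controls the number of relators used (Proposition \ref{genus}). Section 5 proves the main theorems, and its last subsection constructs the exceptional classes.

\section{Preliminaries on norms and surfaces}

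We will use the following decomposition. For $a\in\R^N$, let $a^{(j)}$ be the vector that is zero outside the $j$ largest coordinates of $a$ and equals their signs on them. Ties, and the signs of zero coordinates, are fixed arbitrarily. With $a^*_{N+1}=0$,
\begin{equation}\label{layers}
a=\sum_j(a_j^*-a_{j+1}^*)\,a^{(j)},\qquad |a|_u\geq\sum_j(a_j^*-a_{j+1}^*)\,j\,u_j .
\end{equation}
Splitting the sum at $\sqrt j$ shows that
\begin{equation}\label{sumw}
w_1+\dots+w_j\leq C\,j\,w_j .
\end{equation}

\subsection{Quasimorphisms}

The \textit{defect} of $\varphi:F\to\R$ is $\sup|\varphi(gh)-\varphi(g)-\varphi(h)|$. A function of finite defect is a \textit{quasimorphism}, and it is \textit{homogeneous} if $\varphi(g^n)=n\varphi(g)$ for all $n\in\mathbb Z$. Homogeneous quasimorphisms are invariant under conjugation. A quasimorphism of defect $D$ is within distance $D$ of its homogenization, which has defect at most $2D$ (\cite{Cal09a} Chapter 2).

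A \textit{chain} is a finite real combination of elements of $F$. We extend $\varphi$ and $\ab$ linearly to chains.

\begin{nota} Let $\Q$ be the set of homogeneous quasimorphisms of defect at most $1$ that vanish on $x_1,\dots,x_m$. For a chain $\gamma$ we put $S(\gamma)=\sup_{\varphi\in\Q}\varphi(\gamma)$. This is a seminorm. For $a\in\R^N$ we put $S(a)=S(\sum a_ir_i)$.
\end{nota}

\begin{lem}\label{elementary} Let $\varphi\in\Q$. Then $|\varphi(u_1\cdots u_k)-\sum\varphi(u_i)|\leq k-1$ and $|\varphi(u)|\leq|u|$. Changing one letter of a word changes $\varphi$ by at most $2$.
\end{lem}
\begin{proof} The first two claims follow by induction. If $y$ is a letter, then $\varphi(uyv)=\varphi(yvu)$ is within $1$ of $\varphi(vu)$.
\end{proof}

For a compact oriented surface $Y$, let $\chi^-(Y)$ be the sum of $\min\{\chi,0\}$ over its components. We identify $F$ with the fundamental group of the rose $X^{(1)}$.

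\begin{thm}[\cite{Cal09a}, Proposition 2.74 and Theorem 2.79]\label{bavard} If $\ab(\gamma)=0$, then $S(\gamma)=2\scl(\gamma)$. If moreover $\gamma=\sum n_ig_i$ is integral, then $S(\gamma)=\inf-\chi^-(Y)/n$. The infimum is over $n\geq1$ and maps $Y\to X^{(1)}$ whose boundary components wrap around the loops $g_i$, with total degree $nn_i$ around $g_i$.
\end{thm}

\begin{thm}[\cite{Cal09a} \S1.2.5]\label{surfaces} For a rational class $\alpha\in H_2(X;\R)$ we have $\|\alpha\|=\inf-2\chi^-(\Sigma)/n$. The infimum is over $n\geq1$ and maps from closed oriented surfaces $\Sigma$ to $X$ representing $n\alpha$.
\end{thm}

A loop wrapping around $r_i$ bounds a disc in $X$. Capping off the surfaces of Theorem \ref{bavard} therefore gives the well-known inequality
\begin{equation}\label{cap}
\|\alpha\|\leq2S(\alpha)=4\scl(\alpha).
\end{equation}
It extends to all real classes, because rational classes are dense in $H_2(X;\R)$.

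\subsection{Pictures}

We use pictures, the duals of van Kampen diagrams (see \cite{BP93}). By transversality, a map from a closed oriented surface $\Sigma$ to $X$ is homotopic to a map described as follows.

There are finitely many disjoint \textit{discs} in $\Sigma$, each with a label $(i,s)$, $s=\pm1$, and mapped to the cell of $r_i$ with degree $s$. Their complement maps to the rose. The boundary of a disc carries $\ell$ marked points. They correspond to the positions $1,\dots,\ell$ of $r_i$, counterclockwise if $s=1$ and clockwise otherwise. The preimage of the midpoints of the edges of the rose consists of closed curves, which we ignore, and of disjoint \textit{arcs} joining the marked points in pairs. Write $r_i[p]$ for the $p$-th letter of $r_i$. An arc from position $p$ of a disc $(i,s)$ to position $p'$ of a disc $(i',s')$ satisfies
\[r_i[p]^{s}=r_{i'}[p']^{-s'}.\]
The $i$-th coordinate of the class represented is the number of discs labelled $(i,1)$ minus the number labelled $(i,-1)$.

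The picture is \textit{reduced} if no arc has $(i,p)=(i',p')$. Such an arc would force $s=-s'$, and its two discs could be cancelled by a homotopy. So every map has a reduced picture. In particular, if no reduced picture on the sphere contains a disc, then $X$ is aspherical.

A \textit{corner} is a part of the boundary of a disc between two consecutive marked points. The \textit{base corner} lies between positions $\ell$ and $1$. A \textit{region} is a component of the complement of the discs and arcs. A \textit{bigon} is a region that is an open disc with two sides along arcs.

\begin{defi} Two arcs are \textbf{parallel} if they bound a bigon that has no base corner. A \textbf{strip} is a class of the equivalence relation generated by parallelism. Its \textbf{width} $|b|$ is its number of arcs.
\end{defi}

The arcs of a strip form a linear chain, since a cyclic chain would go around a disc and meet its base corner. So each of the two \textit{ends} of a strip $b$ is an interval of $|b|$ positions on a disc. If the two discs have opposite signs, the arcs match the ends by a translation and matched letters are equal. Otherwise they match them by a reflection and matched letters are inverse.

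\begin{lem}\label{euler} A picture with $V\geq1$ discs and $E$ strips on a connected surface $\Sigma$ satisfies $E\leq4V-3\chi(\Sigma)$.
\end{lem}
\begin{proof} Let $B$ be the number of bigons without a base corner. There are $E+B$ arcs, and the other regions have $2E$ sides in total. No disc region has only one side, because the relators are cyclically reduced. Let $R_2\leq V$ be the number of remaining bigons, and $R_3$ the number of disc regions with at least three sides. Then $2R_2+3R_3\leq2E$. Regions that are not discs have Euler characteristic at most $0$, so
\[\chi(\Sigma)\leq V-E+R_2+R_3\leq V-E+\frac{2E+V}{3}.\qedhere\]
\end{proof}

\subsection{Separators}

A graph with $V$ vertices on an orientable surface of genus $g$ can be made planar by deleting $O(\sqrt{gV})$ vertices \cite{DV95}. A planar graph can be split into components with at most $M$ vertices by deleting $O(V/\sqrt M)$ vertices \cite{LT80}. Together these give the following.

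\begin{thm}\label{separator} Let a graph with $V$ vertices be embedded in a closed orientable surface of genus $g$, and let $M\geq1$. One can delete at most $C\sqrt{gV}+CV/\sqrt M$ vertices so that every remaining component has at most $M$ vertices.
\end{thm}

\section{Random words}

From now on we omit ``for $\ell$ large enough''. The threshold depends only on $m$ and $d$.

In the \textit{reduced model}, the $r_i$ are independent uniform reduced words of length $\ell$. There each letter takes any given value with probability at most $1/q$, conditionally on the previous letters. Such a word is cyclically reduced with probability at least $2/3$. Hence
\begin{equation}\label{compare}
\E f\leq(3/2)^j\,\E_{\mathrm{red}}f\quad\text{for every function $f\geq0$ of $j$ relators.}
\end{equation}

\begin{lem}\label{azuma} In the reduced model, let $f$ be a function of $j$ words that is $2$-Lipschitz for the Hamming distance. Then $f$ has variance at most $9j\ell$, and $\Pr(f\geq\E f+t)\leq\exp(-t^2/18j\ell)$ for $t\geq0$.
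\end{lem}
\begin{proof} Reveal the letters one at a time. Given two values of a letter, couple the two continuations so that they merge at each step with probability $1-1/q$. The expected number of differing letters is at most $\sum_{k\geq0}q^{-k}\leq3/2$. So the martingale increments of $f$ are bounded by $3$. This gives the variance bound, and Azuma's inequality gives the tail bound.
\end{proof}

\subsection{Combinations of random relators}

For a single word, the upper bound by cancelling blocks and the lower bound by counting quasimorphisms are known from \cite{CM15} and \cite{CW13}. We need them for families of any size and with arbitrary coefficients.

\begin{lem}\label{blocks} Fix a vector $a$ with $j$ coordinates equal to $\pm1$ and the others zero. In both models, $S(a)\leq Cjw_j+Z$ for a random variable $Z\geq0$ with $\E Z\leq C(j\ell)^{4/5}$.
\end{lem}
\begin{proof} Inverting a relator preserves its law, so we may assume that the signs are positive. Let $\lambda=\lfloor\frac14\log(j\ell)\rfloor$. Cut each of the $j$ words into $\lceil\ell/\lambda\rceil\leq Cw_j$ blocks of length at most $\lambda$. For a reduced word $u$, let $Y_u$ be the number of blocks equal to $u$ minus the number equal to $u^{-1}$. By Lemma \ref{elementary}, every $\varphi\in\Q$ satisfies
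\[\varphi\Big(\sum a_ir_i\Big)\leq Cjw_j+\frac12\sum_{|u|\leq\lambda}Y_u\varphi(u)\leq Cjw_j+Z,\qquad Z=\lambda\sum_{|u|\leq\lambda}|Y_u| .\]
In both models the law of each block is invariant under inversion. So $Y_u$ is a sum of $j$ independent centred variables. Each has second moment at most $14\ell$, by Lemma \ref{azuma} and \eqref{compare}. Hence $\E Z\leq C\lambda q^\lambda\sqrt{j\ell}\leq C(j\ell)^{4/5}$.
\end{proof}

\begin{prop}\label{upper}\
\begin{enumerate}
\item A.a.s.\ $S(a)\leq C|a|_{w^+}$ for all $a\in\R^N$.
\item If $a$ is non-random, then a.a.s.\ $S(a)\leq C|a|_w$.
\end{enumerate}
\end{prop}
\begin{proof} 1. Let $a$ be as in Lemma \ref{blocks}. In the reduced model $S(a)$ has mean at most $Cjw_j$, and it is $2$-Lipschitz by Lemma \ref{elementary}. Apply Lemma \ref{azuma} with
\[t=jw_j+6j\sqrt{(\ln q)\,\ell\log(qN/j)} .\]
We have $jw_j^2/18\ell\geq\sqrt{j\ell}$. So the probability that $S(a)>Cjw_j^+$ is at most $e^{-\sqrt{j\ell}}(qN/j)^{-2j}$.

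There are at most $(2eN/j)^j$ such vectors, and \eqref{compare} costs a factor $(3/2)^j$. Since $3eN/j\leq(qN/j)^2$, the total probability of failure is at most $\sum_je^{-\sqrt{j\ell}}\to0$. The claim for all $a$ follows from \eqref{layers}.

2. Apply Lemma \ref{blocks} to each $a^{(j)}$ in \eqref{layers}. Since $(j\ell)^{4/5}\leq\ell^{-1/6}jw_j$, we get $S(a)\leq C|a|_w+Z$ with $\E Z\leq C\ell^{-1/6}|a|_w$. Now use Markov's inequality.
\end{proof}

\begin{prop}\label{lower} If $a$ is non-random, then a.a.s.\ $S(a)\geq c|a|_w-C|a|_1$.
\end{prop}
\begin{proof} By symmetry we may assume $a_1\geq\dots\geq a_N\geq0$. Let $\mu_i=\lceil10\log(i\ell)\rceil$. In $r_i$, take $\lfloor\ell/\mu_i\rfloor$ disjoint blocks of length $\mu_i$ at fixed positions. As in \cite{EF97}, let $n(g)$ be the largest number of disjoint subwords of the reduced word $g$ that are equal to blocks. Put $h(g)=n(g)-n(g^{-1})$.

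If the product $uv$ is reduced, then $n(uv)-n(u)-n(v)\in\{0,1\}$, so $|h(uv)-h(u)-h(v)|\leq1$. Therefore $h$ has defect at most $3$. Let $\bar h$ be its homogenization. The probability that some block is a power of a letter is at most $C\ell\sum_iq^{-\mu_i}\to0$. So a.a.s.\ $\bar h/6\in\Q$.

Let $X_i$ count the pairs formed by a block and an occurrence of its inverse in $r_i$. A subword of a reduced word cannot overlap an occurrence of its inverse, because the overlap would be its own inverse. Thus
\[\E X_i\leq C\ell^2\sum_{k}q^{-\mu_k}\leq C\ell^{-8},\]
and a.a.s.\ $\sum a_iX_i\leq|a|_1$. Since $\bar h(r_i)\geq\lfloor\ell/\mu_i\rfloor-X_i-3$, we conclude that $6S(a)\geq\frac1{11}|a|_w-5|a|_1$.
\end{proof}

\subsection{Repetitions in ordered families}

Consider a sequence $(i_1,\dots,i_j)$ of distinct indices. We call $t$ the \textit{rank} of $r_{i_t}$. The pairs $(t,p)$ formed by a rank and a position are ordered lexicographically.

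\begin{defi} A \textbf{copying rule} consists of a rank $t$, an interval of positions $I$, a rank $t'\leq t$ called the \textbf{source}, and a translation or reflection $\theta:I\to\{1,\dots,\ell\}$. We require that $(t',\theta(p))<(t,p)$ for all $p\in I$.

The rule \textbf{holds} if, for all $p\in I$, the letter $r_{i_t}[p]$ equals $r_{i_{t'}}[\theta(p)]$ in the case of a translation, and its inverse in the case of a reflection. Its \textbf{excess} is $|I|-5\log(t'\ell)$. Rules are \textbf{disjoint} if their sets $\{t\}\times I$ are.
\end{defi}

\begin{lem}\label{copies} A.a.s., for every $j$ and every sequence $(i_1,\dots,i_j)$, every family of disjoint rules that hold has total excess at most $jL$.
\end{lem}
\begin{proof} Fix the sequence. Let $W$ be the sum of $q^{\,\text{total excess}}$ over all families of disjoint rules that hold.

Each letter covered by a family is prescribed by an earlier letter. By \eqref{compare}, a given family therefore holds with probability at most $(3/2)^jq^{-\sum|I|}$. There are at most $2\ell^3$ rules with given $t$ and $t'$. Hence
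\[\E W\leq\Big(\frac32\Big)^j\prod_{\text{rules}}\big(1+(t'\ell)^{-5}\big)\leq\Big(\frac32\Big)^j\exp\Big(j\sum_{t'\geq1}\frac{2\ell^3}{(t'\ell)^5}\Big)\leq2^j .\]
A family of total excess larger than $jL$ forces $W>(N\ell)^j$. There are at most $N^j$ sequences of length $j$. So the probability of failure is at most $\sum_{j\geq1}(2/\ell)^j\to0$.
\end{proof}

\section{Pictures over a random presentation}

In this section we assume the conclusion of Lemma \ref{copies}. All the arguments are then deterministic.

\subsection{The total width of strips}

A picture may use the same relator many times. We handle this by ordering the relators by multiplicity and summing by parts, as Y. Ollivier does for abstract diagrams in \cite{Oll04} and \cite{Oll05}.

Let $\mathcal D$ be a set of discs in a picture. Rank the relators that occur in $\mathcal D$ so that their multiplicities satisfy $n_1\geq n_2\geq\cdots$. Discs of both signs are counted. For a strip $b$ with both ends on discs of $\mathcal D$, let $t(b)$ be the smaller of the ranks at its ends.

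\begin{prop}\label{widths} For every set $\mathcal D$ of discs in a reduced picture,
\[\sum_b\big(|b|-5\log(t(b)\ell)\big)_+\leq L\,|\mathcal D|,\tag{$\star$}\]
where the sum is over the strips with both ends on discs of $\mathcal D$.
\end{prop}
\begin{proof} We attach to each such strip $b$ a copying rule that holds, with source $t(b)$, whose interval is one of the ends of $b$.

If the two ranks differ, we take the end of larger rank. Suppose that they are equal. If the matching is a translation, it is not the identity, because the picture is reduced. If it is a reflection, the two intervals of positions are disjoint, because a subword cannot overlap its inverse. In both cases we take the end that starts later.

Rules placed on the same disc are disjoint. For each disc, add up the positive excesses of the rules placed on it. Let $e_t$ be the largest of these sums among the discs of rank $t$. Choose a maximizing disc in each of the ranks $1,\dots,k$, and apply Lemma \ref{copies} to the first $k$ relators. This gives $e_1+\dots+e_k\leq kL$. The left side of $(\star)$ is then at most
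\[\sum_tn_te_t=\sum_k(n_k-n_{k+1})(e_1+\dots+e_k)\leq L\sum_k(n_k-n_{k+1})k=L|\mathcal D|.\qedhere\]
\end{proof}

\subsection{The number of discs and the genus}

Isoperimetric inequalities for non-planar complexes with a bounded number of faces are known (see \cite{Odr18}). Here neither the number of discs nor the genus is bounded. Separators take the place of Gromov's local-global principle.

\begin{prop}\label{genus} Consider a reduced picture with $V\geq1$ discs on a connected closed oriented surface $\Sigma$. Then $\kappa=-\chi(\Sigma)$ is positive and
\[V\leq\frac{C\kappa}{\varepsilon^2K}.\]
In particular $X$ is aspherical.
\end{prop}
\begin{proof} Let $g$ be the genus and $E$ the number of strips. The widths add up to $\ell V/2$, and $E\leq4V+3\kappa$ by Lemma \ref{euler}.

\medskip\noindent\textbf{Step 1: the case $K\geq84$.} Apply $(\star)$ to the set of all discs. Since $t(b)\leq N$, we get
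\[\ell V/2\leq LV+5LE\leq21LV+15L\kappa .\]
Dividing by $L$ gives $KV/4\leq15\kappa$, which proves the claim. From now on $K<84$, so it is enough to show that $V\leq C\varepsilon^{-2}\kappa$.

\medskip\noindent\textbf{Step 2: deleting discs.} View the discs and arcs as a graph. Suppose that deleting $V_0$ discs leaves components with at most $\ell$ discs each. At most $\ell V_0$ arcs meet a deleted disc. Apply $(\star)$ to each component, with its own ranking. The ranks are then at most $\ell$, so
\[\ell V/2\leq\ell V_0+LV+10E\log\ell .\]
We have $L\leq d\ell+\log\ell$ and $E\leq4V+6g$. It follows that
\begin{equation}\label{delete}
\frac{\varepsilon V}{4}\leq V_0+\frac{60\,g\log\ell}{\ell}.
\end{equation}

\medskip\noindent\textbf{Step 3: conclusion.} If $V\leq\ell$, we can take $V_0=0$. Then \eqref{delete} gives $g\geq2V$.

Suppose that $V>\ell$. By Theorem \ref{separator} we can take $V_0\leq C\sqrt{gV}+CV/\sqrt\ell$. Either $g\geq V$, or \eqref{delete} gives $\varepsilon V/8\leq C\sqrt{gV}$. In both cases $g\geq c\,\varepsilon^2V>c\,\varepsilon^2\ell\geq2$.

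So we always have $g\geq2$ and $g\geq c\,\varepsilon^2V$. Finally, $\kappa=2g-2\geq g$.
\end{proof}

\section{The simplicial norm of random groups}

\subsection{The main estimates}

\begin{proof}[Proof of Theorem \ref{T1} and Theorem \ref{T2}.1] The upper bounds on $\|\alpha\|$ follow from \eqref{cap} and Proposition \ref{upper}.1.

For the lower bounds, assume the conclusion of Lemma \ref{copies}. By continuity we may take $\alpha$ rational. Let $\Sigma\to X$ represent $n\alpha$. As $X$ is aspherical, we may discard the spherical components. Put $\kappa=-\chi(\Sigma)$, and take a reduced picture with $V$ discs and $E$ strips. Summing Lemma \ref{euler} and Proposition \ref{genus} over the components gives
\begin{equation}\label{VE}
KV\leq C\varepsilon^{-2}\kappa,\qquad E\leq4V+3\kappa .
\end{equation}

Removing the discs leaves a surface mapping to the rose, with $-\chi^-=\kappa+V$. Up to orientation, its boundary is a sum of loops $r_i^{\pm1}$ with signed count $n\alpha$. By Theorem \ref{bavard},
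\[nS(\alpha)\leq\kappa+V\leq\Big(1+\frac C{\varepsilon^2K}\Big)\kappa .\]
Taking the infimum in Theorem \ref{surfaces} proves Theorem \ref{T1}.

Now rank the relators by their multiplicities $n_t$ in the whole picture. The relator $r_i$ occurs at least $n|\alpha_i|$ times, so $n_t\geq n\alpha^*_t$. Give the weight $w_t^-$ to each marked point on a disc of rank $t$. The sequence $w^-$ is non-increasing, so
\[\ell\sum_tn_tw_t^-\leq2\sum_b|b|\,w^-_{t(b)} .\]
Since $w_t^-\leq w_t$ and $w_t^-\leq K^2$, we have
\[|b|\,w^-_{t(b)}\leq5\ell+K^2\big(|b|-5\log(t(b)\ell)\big)_+ .\]
Sum over $b$, and use $(\star)$ together with $K^2L=K\ell$. With \eqref{VE}, this gives
\[n|\alpha|_{w^-}\leq\sum_tn_tw^-_t\leq10E+2KV\leq C\varepsilon^{-2}\kappa .\]
We conclude again by Theorem \ref{surfaces}.
\end{proof}

As $w_j^-\geq K\geq1$, we have shown in particular that a.a.s.\ every class satisfies
\begin{equation}\label{both}
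S(\alpha)+K|\alpha|_1\leq C\varepsilon^{-2}\|\alpha\| .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}.2] If $\log N<\ell^{1/3}$, then $K\geq\frac12\ell^{2/3}$. Hence $w^-=w$ and $w^+\leq Cw$, and the first assertion of the theorem applies.

Suppose that $\log N\geq\ell^{1/3}$. Write $a-\alpha=\Pi a$, where $\Pi$ is the orthogonal projection on $H_2(G;\R)^\perp$. Its rank is at most $m$. The law of the relators is invariant under permuting and inverting them. So $\E\Pi$ commutes with all signed permutation matrices and is therefore scalar. Thus
\[\E|\Pi a|_2^2\leq\frac mN|a|_2^2 .\]

We have $w_j\leq2K\leq2\ell^{2/3}$ for $j\geq\sqrt N$, and $w_j\leq\ell$ for all $j$. Also $\sum_j\log(qN/j)\leq CN$. Therefore $\sum_j(w_j^+)^2\leq CN\ell^{4/3}$. Moreover $\sqrt j\leq C\frac{\log\ell}{\ell}jw_j$, so \eqref{layers} gives $|a|_2\leq C\frac{\log\ell}\ell|a|_w$. By the Cauchy--Schwarz inequality,
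\[\E|\Pi a|_{w^+}\leq C\ell^{2/3}|a|_2\leq C\ell^{-1/3}(\log\ell)\,|a|_w .\]
Hence a.a.s.\ $|a-\alpha|_{w^+}\leq\ell^{-1/4}|a|_w$, which contains the last claim.

It follows that $|\alpha|_w=(1+o(1))|a|_w$ and $|\alpha|_1=|a|_1+o(|a|_w)$. By Proposition \ref{upper}.1, also $S(\alpha)=S(a)+o(|a|_w)$. Propositions \ref{upper}.2 and \ref{lower} now give, a.a.s.,
\[c|\alpha|_w-C|\alpha|_1\leq S(\alpha)\leq C|\alpha|_w .\]
The theorem follows from \eqref{cap} and \eqref{both}.
\end{proof}

We deduce the two corollaries before proving Theorem \ref{T3}.

\begin{proof}[Proof of Corollary \ref{C4}] Here $K\sim1/d$ and $w_1^+\sim\sqrt d\,\ell$. Theorem \ref{T2}.1 gives the lower bound on the minimum and the upper bound on the maximum. Theorem \ref{T3}.1 with $j=1$ gives the lower bound on the maximum.

For the last bound, apply Theorem \ref{T2}.2 to $a=(1,\dots,1)$. By \eqref{sumw} we have $|a|_w\leq CNK$. So $\|\alpha\|\leq CNK$ and $|\alpha-a|_1\leq|\alpha-a|_w/K=o(N)$.
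\end{proof}

\begin{proof}[Proof of Corollary \ref{C5}] In the first case we may take $d=\frac14$. The sequences $w^-$, $w$ and $w^+$ agree up to factors depending on $m$ and $A$, so Theorem \ref{T2}.1 applies.

In the second case, take the class of Theorem \ref{T3}.1 with $j=\lceil\sqrt N\rceil$. By \eqref{sumw} it has $|\alpha|_w\leq Cj\ell/\log N$. Thus $\|\alpha\|/|\alpha|_w\geq c\,\varepsilon^2(\log N)^{3/2}\ell^{-1/2}$, which tends to infinity.
\end{proof}

\subsection{Exceptional classes}

In this subsection $\log N\geq\ell^{1/3}$, so $N$ exceeds every fixed power of $\ell$.

\begin{proof}[Proof of Theorem \ref{T3}.1] Write $x=x_1$ and $y=x_2$. For $g\in F$, count subwords in the cyclic reduction of $g$, and put
\[\psi(g)=\#(xy)-\#(y^{-1}x^{-1})-\#(yx)+\#(x^{-1}y^{-1}).\]
This is the homogenization of a difference of two counting quasimorphisms of defect at most $3$, so $\psi/12\in\Q$. Writing a word backwards, without inverting its letters, preserves the law of a relator and its abelianization. It changes the sign of $\psi$.

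\medskip\noindent\textbf{Step 1: a tail estimate.} We claim that there are constants $c_1,C_1>0$ such that
\begin{equation}\label{tail}
p(t):=\Pr(\psi(r_1)\geq t)\geq c_1q^{-C_1t^2/\ell}\qquad\text{for }0<t\leq c_1\ell .
\end{equation}
The words $xyx^{-1}y^{-1}x$ and $xy^{-1}x^{-1}yx$ have the same first and last letters. They contribute $2$ and $-2$ to $\psi$. Take $\lfloor\ell/5\rfloor$ disjoint blocks of length $5$ in $r_1$, and let $T$ be the set of blocks equal to one of these two words. In the reduced model $\E|T|\geq c\ell$. By Lemma \ref{azuma} and \eqref{compare}, there is $c_0>0$ such that $|T|\geq c_0\ell$ with probability at least $\frac12$.

Condition on $T$ and on the letters outside its blocks. Then $\psi(r_1)$ is a constant plus twice a sum of $|T|$ independent uniform signs. A sum of $n$ such signs is at least $s$ with probability at least $ce^{-Cs^2/n}$ for $0\leq s\leq n/2$. This bounds $\Pr(|\psi(r_1)|\geq t)=2p(t)$ from below and proves \eqref{tail}.

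\medskip\noindent\textbf{Step 2: pairing relators.} Fix an integer $1\leq t\leq\ell$ with $Np(t)\geq2\sqrt N$. For $v\in\mathbb Z^m$, let $N_v^\pm$ be the number of relators with $\ab=v$ and $\pm\psi\geq t$. By the symmetry above, both are binomial with the same mean $Np_v$, and $\sum_vp_v=p(t)$. At most $(2\ell+1)^m$ values of $v$ occur, so
\[\E\sum_v\big(|N_v^+-Np_v|+|N_v^--Np_v|\big)\leq2\sqrt{(2\ell+1)^mNp(t)} .\]
Hence $\sum_v\min\{N_v^+,N_v^-\}\geq Np(t)/2$, except with probability at most $C\ell^{m/2}N^{-1/4}$. So a.a.s.\ this holds for all such $t$. Since $\psi$ takes integer values, it then also holds for real $t>0$ with $Np(t)\geq2\sqrt N$.

\medskip\noindent\textbf{Step 3: the class.} Let $\sqrt N\leq j\leq c_1^2N/(4q)$. Put $t=c_2\sqrt{\ell\log(qN/j)}$, where $0<c_2\leq c_1$ and $C_1c_2^2\leq\frac12$. Then $t\leq c_1\ell$, and \eqref{tail} gives
\[p(t)\geq c_1\sqrt{j/(qN)}\geq2j/N .\]
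By Step 2 there are $j$ disjoint pairs $(i,i')$ with $\ab(r_i)=\ab(r_{i'})$ and $\psi(r_i)-\psi(r_{i'})\geq2t$. The sum of the differences $r_i-r_{i'}$ is a class $\alpha$ with $S(\alpha)\geq jt/6$. We conclude by \eqref{both}.

For $j<\sqrt N$, keep $j$ of the pairs found for $\lceil\sqrt N\rceil$. This changes $\log(qN/j)$ only by a bounded factor.
\end{proof}

For the second assertion, we use the relators of index larger than $N/2$ to imitate short words. Put $\lambda=\lfloor\frac1{20}\log N\rfloor$, so that $\ell/\lambda\leq CK$. Call a reduced word \textit{framed} if it has length at most $\lambda+4$ and its last letter is the inverse of its first.

\begin{lem}\label{imitate} A.a.s., for every framed word $u$ there is a combination $\rho_u$ of the relators of index larger than $N/2$ such that
\[S(\rho_u-u)\leq CK,\qquad|\ab(\rho_u)-\ab(u)|_1\leq1/\ell .\]
\end{lem}
\begin{proof} Let $I_u$ be the set of indices $i>N/2$ such that $r_i$ begins with $u$. A relator begins with $u$ with probability at least $cq^{-\lambda}\geq cN^{-1/20}$, and there are at most $CN^{1/20}$ framed words. By Chebyshev's inequality, a.a.s.\ $|I_u|\geq N^{9/10}$ for all $u$. Let $\rho_u$ be the average of the $r_i$ over $i\in I_u$.

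Let $z$ be the first letter of $u$, and write $r_i=uv_i$ for $i\in I_u$. Given $I_u$, the $v_i$ are independent. Each is uniform among the reduced words of its length that neither begin with $z$ nor end with $z^{-1}$. This law is invariant under inversion. Cut $v_i$ into at most $CK$ blocks of length at most $2\lambda$, using a partition that is symmetric about the middle.

For a reduced word $v$, let $Y_{u,v}$ be the average over $I_u$ of the number of blocks equal to $v$ minus the number equal to $v^{-1}$. It is an average of independent centred variables bounded by $\ell$. So, given $I_u$ with $|I_u|\geq N^{9/10}$, the mean of $|Y_{u,v}|$ is at most $\ell N^{-9/20}$. There are at most $CN^{3/20}$ pairs $(u,v)$ with $|v|\leq2\lambda$. Hence a.a.s.\ $\sum_{u,v}|Y_{u,v}|\leq\ell^{-2}$.

By Lemma \ref{elementary}, every $\varphi\in\Q$ then satisfies
\[|\varphi(\rho_u)-\varphi(u)|\leq CK+\lambda\sum_v|Y_{u,v}|\leq CK .\]
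Similarly, $\ab(\rho_u)-\ab(u)=\frac12\sum_vY_{u,v}\ab(v)$ has norm at most $\lambda\ell^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}.2] Let $i\leq N/2$, and cut $r_i$ into at most $CK$ blocks of length at most $\lambda$. For each block $v$, choose letters $z,z_1,z_2$ such that $u(v)=zz_1vz_2z^{-1}$ is reduced. This is possible because there are at least four letters. The word $u(v)$ is framed, and it satisfies $S(u(v)-v)\leq2$ and $|\ab(u(v))-\ab(v)|_1\leq2$. By Lemmas \ref{elementary} and \ref{imitate}, the chain
\[\gamma=r_i-\sum_v\rho_{u(v)}\]
has $S(\gamma)\leq CK^2$ and $|\ab(\gamma)|_1\leq CK$.

It remains to cancel $\ab(\gamma)$. For each generator $x_k$, take a framed word $u_k=zx_kz^{-1}$. Then $S(\rho_{u_k})\leq CK$, and $\ab(\rho_{u_k})$ is within $1/\ell$ of the $k$-th basis vector. So we can subtract from $\gamma$ a combination of the $\rho_{u_k}$, with coefficients bounded by $CK$, and obtain a class $\alpha^i\in H_2(G;\R)$ with $S(\alpha^i)\leq CK^2$.

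Among the first $\lfloor N/2\rfloor$ coordinates of $\alpha^i$, the $i$-th equals $1$ and the others vanish. By \eqref{cap}, the class $\alpha=\sum a_i\alpha^i$ has the required properties.
\end{proof}

\begin{thebibliography}{Cal09a}
\bibitem[BP93]{BP93} W. A. Bogley and S. J. Pride, \emph{Calculating generators of $\Pi_2$}, in Two-dimensional homotopy and combinatorial group theory, London Math. Soc. Lecture Note Ser. 197 (1993).
\bibitem[Cal09a]{Cal09a} D. Calegari, \emph{scl}, MSJ Memoirs 20 (2009).
\bibitem[Cal09b]{Cal09b} D. Calegari, \emph{Stable commutator length is rational in free groups}, J. Amer. Math. Soc. 22 (2009).
\bibitem[CM15]{CM15} D. Calegari and J. Maher, \emph{Statistics and compression of scl}, Ergodic Theory Dynam. Systems 35 (2015).
\bibitem[CW13]{CW13} D. Calegari and A. Walker, \emph{Random rigidity in the free group}, Geom. Topol. 17 (2013).
\bibitem[CW15]{CW15} D. Calegari and A. Walker, \emph{Random groups contain surface subgroups}, J. Amer. Math. Soc. 28 (2015).
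\bibitem[DV95]{DV95} H. N. Djidjev and S. M. Venkatesan, \emph{Planarization of graphs embedded on surfaces}, WG '95, Lecture Notes in Comput. Sci. 1017 (1995).
\bibitem[EF97]{EF97} D. B. A. Epstein and K. Fujiwara, \emph{The second bounded cohomology of word-hyperbolic groups}, Topology 36 (1997).
\bibitem[Gro82]{Gro82} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).
\bibitem[Gro93]{Gro93} M. Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182 (1993).
\bibitem[Gro03]{Gro03} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. 13 (2003).
\bibitem[HL22]{HL22} N. Heuer and C. L\"oh, \emph{Simplicial volume of one-relator groups and stable commutator length}, Algebr. Geom. Topol. 22 (2022).
\bibitem[LT80]{LT80} R. J. Lipton and R. E. Tarjan, \emph{Applications of a planar separator theorem}, SIAM J. Comput. 9 (1980).
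\bibitem[Min01]{Min01} I. Mineyev, \emph{Straightening and bounded cohomology of hyperbolic groups}, Geom. Funct. Anal. 11 (2001).
\bibitem[Odr18]{Odr18} T. Odrzyg\'o\'zd\'z, \emph{Cubulating random groups in the square model}, Israel J. Math. 227 (2018).
\bibitem[Oll04]{Oll04} Y. Ollivier, \emph{Sharp phase transition theorems for hyperbolicity of random groups}, Geom. Funct. Anal. 14 (2004).
\bibitem[Oll05]{Oll05} Y. Ollivier, \emph{A January 2005 invitation to random groups}, Ensaios Matem\'aticos 10 (2005).
\end{thebibliography}

\end{document}
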